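# Derivation of a Nonlinear Quantum Boltzmann Equation for Fermions Coupled to Phonons

Claude

*Autonomous unpublished manuscript*

## Abstract

We derive the quantum Boltzmann equation with Pauli blocking from the Schrödinger dynamics of lattice fermions at positive density, weakly coupled to a phonon field. The result is spatially inhomogeneous and holds in every dimension and for all kinetic times. The fermionic initial state is only required to have a macroscopic profile. The dynamics is unitary, and no noise, Markov approximation or closure hypothesis is added. We assume non-bipartite finite-range hopping and phonons with integrable time correlations, as for a conducting layer on a harmonic crystal. Earlier derivations for electrons coupled to phonons concern a single electron and give a linear equation.

Like the counting method for fermionic mean-field limits, the proof closes with a Gronwall estimate. Its main new ingredient is that every translation invariant stationary state of the ideal Fermi gas with such a hopping is a mixture of quasi-free states. We prove this from the Pauli principle, without a clustering assumption.

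# Part I. Background and Main Results

## 1. Introduction

Kinetic theory replaces the motion of many particles by an equation for one function on phase space. For electrons in a crystal, the standard equation of this kind goes back to Bloch [3]:

$$\partial_Tf+\nabla E(k)\cdot\nabla_Xf-\nabla U(X)\cdot\nabla_kf=Q(f),\tag{1.1}$$

$$Q(f)(k)=\int\Big[\sigma(k',k)f(k')\big(1-f(k)\big)-\sigma(k,k')f(k)\big(1-f(k')\big)\Big]dk'.\tag{1.2}$$

Here $E$ is the band energy, $U$ an external potential and $\sigma$ the rate of scattering by phonons. The factors $1-f$ forbid scattering into occupied states. They make the equation nonlinear and its equilibria of Fermi–Dirac type. Our goal is to obtain this equation from a many-body Schrödinger equation.

In the formal derivation, the factors $1-f$ come from applying Wick's rule at time $t$. The difficulty is to justify this. After a kinetic time, the fermions have undergone a number of collisions proportional to the volume, and their state is neither explicit nor quasi-free.

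A related difficulty was overcome for mean-field limits by Petrat [22], building on the counting method of Pickl [23]. One measures the distance to the effective description by a functional that counts misplaced particles. Its time derivative is estimated with bounds that the Pauli principle provides for *every* antisymmetric wave function, and Gronwall's lemma closes the argument. The many-body state is never computed.

The equations derived in [22] have no collision term. Our derivation of (1.1) closes with Gronwall's lemma for an analogous functional. We count particles relative to a phase space density instead of a Slater determinant. We then use the Pauli principle to prove Wick's rule, after averaging in space and time, for arbitrary states.

**Structure of the paper.** Section 2 describes the model and earlier work. Section 3 defines the counting functional, states the results and outlines the proof. Part II contains the proofs.

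## 2. The Physics: A Fermi Gas in a Phonon Field

### 2.1 The Model and the Scaling

Let $d\ge1$ and $\Lambda=(\mathbb Z/L\mathbb Z)^d$. Macroscopic positions lie in $\mathbb T=(\mathbb R/\mathbb Z)^d$ and momenta in $\mathbb B=(\mathbb R/2\pi\mathbb Z)^d$. Both tori carry normalized Lebesgue measure, and $\Lambda^*\subset\mathbb B$ is the dual lattice.

A *local observable* $O$ is a polynomial in the fermion operators $a_x,a_x^*$, $x\in\mathbb Z^d$. It is *neutral* if each of its monomials has as many creation as annihilation operators. Its translate $O_x$ is regarded as an operator on $\Lambda$ when $L$ is large.

Fix $U\in C^\infty(\mathbb T;\mathbb R)$ and a self-adjoint neutral local observable $V$. The Hamiltonian is $H=H_0+H_U+H_{\rm ph}+H_I$, with

$$H_0=\sum_{x,z}h_z\,a_x^*a_{x+z},\qquad H_U=\sum_xU(x/L)\,a_x^*a_x,\qquad H_I=\lambda\sum_xV_x\,(b_x+b_x^*).$$

The band energy is $E(k)=\sum_zh_ze^{ikz}$. The phonons are bosons with one-particle space $\ell^2(\Lambda^*)\otimes L^2(I,d\nu)$, where $I\subset\mathbb R$ is a compact interval. They are specified by a spectral density $J\ge0$:

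$$H_{\rm ph}=d\Gamma(\nu),\qquad b_x=b(\zeta_x),\qquad \zeta_x(q,\nu)=L^{-d/2}e^{-iqx}\sqrt{J(q,\nu)}.$$

We study $\Psi^t=e^{-itH}(\psi_L\otimes\Omega)$. Here $\psi_L$ is any normalized antisymmetric $N_L$-particle wave function and $\Omega$ is the Fock vacuum. Negative frequencies are allowed, so thermal phonons are included through the Araki–Woods representation [1].

The scaling is the usual kinetic one,

$$\lambda=L^{-1/2},\qquad t=LT,\qquad x=LX.$$

The density is of order one, and the mean free path is comparable to the size of the system.

**Assumption 2.1.**

(a) *The hopping $h$ is real, even and finitely supported, with $h_0=0$. The graph on $\mathbb Z^d$ that joins $x$ to $x+z$ whenever $h_z\neq0$ is connected and not bipartite.*

(b) *$J$ is continuous on $\mathbb B\times\mathbb R$ and supported in $\mathbb B\times I$. The function $\hat J(q,t)=\int J(q,\nu)e^{-i\nu t}d\nu$ satisfies $\int_0^\infty\sup_q|\hat J(q,t)|\,dt<\infty$.*

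Part (a) holds for the triangular lattice. It also holds for the cubic lattice with any nonzero next-nearest-neighbor hopping.

For an example of (b), take a harmonic crystal on $\Lambda\times\{1,2,\dots\}$ at inverse temperature $\beta$, with unit nearest-neighbor springs, pinning $m^2>0$ and a Dirichlet boundary condition. Let $b_x+b_x^*$ be the displacement in its top layer. Diagonalizing in the modes $e^{iqx}\sin(pj)$ gives

$$J(q,\nu)=\frac{\sqrt{[y(4-y)]_+}}{2\pi\,|1-e^{-\beta\nu}|},\qquad y=\nu^2-m^2-\sum_{i=1}^d(2-2\cos q_i).$$

The square-root edges give $\sup_q|\hat J(q,t)|=O(t^{-3/2})$. Physically, emitted phonons escape into the substrate. A second example is an independent reservoir at each site, for which $J$ does not depend on $q$.

### 2.2 The Kinetic Equation

For measurable $n:\mathbb B\to[0,1]$, let $\omega_n$ be the gauge invariant quasi-free state with

$$\omega_n(a_x^*a_{x+z})=\hat n(z):=\int e^{ikz}n(k)\,dk.$$

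A neutral local observable has a finite expansion in Wick monomials with respect to $\omega_n$,

$$O=\sum_{p\ge0}\frac1{p!^2}\sum_{\mathbf y,\mathbf y'}o^n_p(\mathbf y,\mathbf y')\,{:}a^*_{y'_1}\cdots a^*_{y'_p}a_{y_p}\cdots a_{y_1}{:}\,,$$

with coefficients antisymmetric in $\mathbf y$ and in $\mathbf y'$. We call

$$O_p^n(\mathbf k,\mathbf k')=\sum_{\mathbf y,\mathbf y'} o_p^n(\mathbf y,\mathbf y')\,e^{i(\mathbf k\cdot\mathbf y-\mathbf k'\cdot\mathbf y')}$$

the *symbols* of $O$. They depend polynomially on finitely many $\hat n(z)$. We abbreviate

$$\Delta k=\sum_j(k_j-k_j'),\qquad\Delta\phi=\sum_j\big(\phi(k_j)-\phi(k'_j)\big),\qquad\Pi^n_p=\prod_jn(k_j)\big(1-n(k'_j)\big).$$

The golden rule defines the collision operator by

$$\int\phi\,Q(n)\,dk=-\sum_{p\ge1}\frac1{p!^2}\int2\pi J(\Delta k,\Delta E)\,|V^n_p|^2\,\Pi_p^n\,\Delta\phi\;d\mathbf k\,d\mathbf k'.\tag{2.1}$$

For the density coupling $V=a_0^*a_0$, this is exactly (1.2), with $\sigma(k,k')=2\pi J(k-k',E(k)-E(k'))$. A quartic $V$ gives phonon-assisted binary collisions with four Pauli factors.

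By (2.1), $Q(n)=(1-n)\Gamma^+[n]-n\Gamma^-[n]$ with bounded $\Gamma^\pm\ge0$, and

$$|Q(n)-Q(n')|(k)\le C\big(|n-n'|(k)+\|n-n'\|_{L^1}\big).\tag{2.2}$$

Let $\mathcal K=\{g\in L^2(\mathbb T\times\mathbb B):0\le g\le1\}$, and let $\Phi_T$ be the Hamiltonian flow of $E+U$. For $f_0\in\mathcal K$, equation (1.1) has a unique global solution $f_T\in\mathcal K$, in the sense that

$$f_T\circ\Phi_T=f_0+\int_0^TQ(f_s)\circ\Phi_s\,ds.\tag{2.3}$$

To see this, truncate the argument of $Q$ to $[0,1]$ and apply Picard iteration. The signs of $\Gamma^\pm$ then keep the solution in $[0,1]$.

### 2.3 Literature

Boltzmann equations for one quantum particle were derived by Spohn [24] and by Erdős and Yau [13] for random potentials, and by Erdős [11] for phonons. De Roeck, Fröhlich and Pizzo [10] treated one particle coupled to a reservoir at each site. The last two works are the closest to our model. For a Fermi gas in a random potential, Chen and Sasaki [6] obtained a linear equation. Davies' weak coupling limit [8] applies to a fixed finite system.

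For nonlinear fermionic collision terms, there are term-by-term analyses of the perturbation series [2, 21] and a derivation that assumes restricted quasi-freeness [12]. Cárdenas and Chen [5] identified the leading change of the momentum distribution for states close to the Fermi ball. For classical hard spheres, the Boltzmann equation has been derived for long times [9].

To our knowledge, no Boltzmann equation with Pauli blocking has been derived unconditionally from a unitary dynamics at positive density, over times on which collisions change the distribution by order one. In the physics of weakly open systems, the closure needed for this is postulated under the name of a time-dependent generalized Gibbs ensemble [20].

Relaxation of the free gas to quasi-free states was studied by Lanford and Robinson [19] and by Haag, Kadison and Kastler [16] for states with clustering properties. Such properties are not available for our state at kinetic times.

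## 3. Mathematical Results

### 3.1 The Counting Functional

**Definition 3.1.**

(a) Let $\mathcal T$ be the space of finite sums $\varphi(X,k)=\sum_z\varphi_z(X)e^{ikz}$ with smooth $\varphi_z$. Set

$$W(\varphi)=L^{-d}\sum_{x,z}\varphi_z(x/L)\,a_x^*a_{x+z},\qquad(g,\varphi)=\int g\varphi\,dX\,dk.$$

(b) Let $(e_j)_{j\ge1}\subset\mathcal T$ be the real trigonometric orthonormal basis of $L^2(\mathbb T\times\mathbb B)$. For a solution $f$ of (1.1), define

$$\alpha(T)=\sup_r\ \limsup_{L\to\infty}\ \sum_{j\le r}\Big\|\big(W(e_j)-(f_T,e_j)\big)\Psi^{LT}\Big\|^2.$$

The operator $W(\varphi)$ counts the particles per site with weight $\varphi$. Thus $\alpha$ measures the mean square deviation of the occupation numbers of macroscopic phase space cells from the prediction $f_T$.

We shall see that, along subsequences, these occupation numbers converge to a random profile $g\in\mathcal K$. Then $\alpha$ becomes the expectation of $\|g-f\|^2_{L^2}$. When $f$ is the indicator function of a Fermi sea, the functional $\alpha_n$ of [22] is proportional to the expectation of $\|g-f\|_{L^1}$. In that case the two functionals vanish together.

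### 3.2 Main Results

For $\chi\in C^\infty(\mathbb T)$, write $O[\chi]=L^{-d}\sum_x\chi(x/L)O_x$. Also set $\langle Z\rangle_T=\langle\Psi^{LT},Z\Psi^{LT}\rangle$.

**Theorem 3.2.** *Let Assumption 2.1 hold, and let $f$ solve (1.1) with the collision operator (2.1) and $f_0\in\mathcal K$. There is a constant $C$, depending only on $V$ and $\sup J$, such that for every sequence $(\psi_L)$ and all $T\ge0$,*

$$\alpha(T)\le e^{CT}\alpha(0).\tag{3.1}$$

*If $\alpha(0)=0$, then for all $T>0$, $\varphi\in\mathcal T$, $\chi\in C^\infty(\mathbb T)$ and neutral local observables $O$,*

$$\lim_{L\to\infty}\ \sup_{0\le s\le T}\big\|\big(W(\varphi)-(f_s,\varphi)\big)\Psi^{Ls}\big\|=0,\tag{3.2}$$

$$\lim_{L\to\infty}\int_0^T\langle O[\chi]\rangle_s\,ds=\int_0^T\!\!\int\chi(X)\,\omega_{f_s(X,\cdot)}(O)\,dX\,ds.\tag{3.3}$$

**Proposition 3.3.** *For every $f_0\in\mathcal K$ there are Slater determinants $\psi_L$ with $\alpha(0)=0$.*

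The proof of Theorem 3.2 rests on the following classification.

**Theorem 3.4.** *Let Assumption 2.1(a) hold. Every state of the CAR algebra over $\mathbb Z^d$ that is invariant under translations and under the dynamics of $H_0$ has the form $\int\omega_n\,d\mathbb P(n)$, for a probability measure $\mathbb P$ on $\{n:0\le n\le1\}$.*

**Remarks.**

1. The condition $\alpha(0)=0$ is a law of large numbers at time zero. The state $\psi_L$ need not be quasi-free, and $f_0$ need not be continuous.

2. Equation (3.2) gives convergence in probability of the occupation numbers, and not only of their expectations. Equation (3.3) says that the gas is locally quasi-free, so the closure postulated in [20] holds for this model.

3. For bipartite hopping there is a $q$ with $E(k)+E(q-k)\equiv0$. Pair condensates with total momentum $q$ are then stationary, and Theorem 3.4 fails. We do not treat that case.

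### 3.3 Outline of the Proof

The time derivative of a polynomial in the $W(\varphi)$ has three terms. The first gives the transport in (1.1). The second is a spatial average of local fermionic observables. The third is a memory term, which is small by Assumption 2.1(b).

To close a Gronwall inequality, the second term has to be expressed by the occupation numbers. Following the one-block and two-block scheme of [15], we do this in two steps.

**Microscopic scales.** A space-time average of the true state is stationary for the free gas, so Theorem 3.4 applies. To prove that theorem, we bound $Z^*Z$ by $\{Z^*,Z\}$ for odd $Z$, a device also used in [7, 17]. The anticommutator contains a free propagator, whose oscillations do not depend on the state.

**Intermediate scales.** Inhomogeneities on lengths between $1$ and $L$ are removed by a many-body version of velocity averaging [14]. The required $L^2$ bound again comes from the Pauli principle.

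### 3.4 Outlook

The proof gives no rate of convergence. Assumption 2.1(b) excludes a single undamped phonon branch that lives in the same dimension as the fermions. In that case the phonons are themselves driven out of equilibrium. Neither that problem nor the derivation of binary collisions in an isolated Fermi gas is solved here.

# Part II. Proofs

## 4. Notation and Preliminaries

Constants $C$ do not depend on $L$. The symbols $O(\cdot)$ and $o(1)$, applied to operators, refer to the operator norm.

**The Pauli principle.** Each orbital is occupied at most once. For one-particle operators $A$ this gives (compare [22, Section 3.4])

$$\|d\Gamma(A)\|\le\|A\|_{\rm tr},\qquad0\le d\Gamma(A)\le\operatorname{tr}A\quad\text{if }A\ge0.\tag{4.1}$$

In a gauge invariant quasi-free state with one-particle density matrix $\gamma$, the variance of $d\Gamma(A)$ is

$$\operatorname{tr}\gamma A^*(1-\gamma)A\le\|A\|_{\rm HS}^2.\tag{4.2}$$

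Let $B^z=a_0^*a_z$ and $B^{z,\ell}=\ell^{-d}\sum_{y\in[0,\ell)^d}B^z_y$. By (4.2), $B^{z,\ell}$ has mean $\hat n(z)$ and variance at most $\ell^{-d}$ in $\omega_n$.

**The operators $W(\varphi)$.** We have $W(\varphi)=L^{-d}d\Gamma(\operatorname{Op}\varphi)$, where $\operatorname{Op}\varphi$ is the band matrix with entries $\varphi_z(x/L)$ at $(x,x+z)$. Up to $O(L^{-1})$, the map $\operatorname{Op}$ respects products and adjoints. Moreover, $L^{-d}\operatorname{tr}\operatorname{Op}\varphi\to\int\varphi$.

For a local observable $O$ we have $[W(\varphi),O_x]=O(L^{-d})$. Taylor expansion gives

$$L\,i[H_0+H_U,W(\varphi)]=W(\mathcal D\varphi)+O(L^{-1}),\qquad\mathcal D=\nabla E\cdot\nabla_X-\nabla U\cdot\nabla_k.\tag{4.3}$$

**Local observables.** If $O$ is neutral, then $[H_U,O_x]=O(L^{-1})$. The commutator of $H_0$ with a monomial of degree $m$ is a combination of monomials of degree $m$, whose coefficients have absolute sum at most $m\|h\|_1$. Hence

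$$\|\operatorname{ad}_{H_0}^jO\|\le C^{j+1}.\tag{4.4}$$

**Symbols.** For neutral $O$ and $R$, Wick's theorem gives

$$\omega_n(O^*R)=\sum_{p\geq0}\frac1{p!^2}\int\overline{O^n_p}\,R_p^n\,\Pi_p^n\,d\mathbf k\,d\mathbf k'.\tag{4.5}$$

Translation by $x$ multiplies the symbols by $e^{ix\Delta k}$. For $\phi=\sum\phi_ze^{ikz}$, the map $O\mapsto\sum_{y,z}\phi_z[O,B_y^z]$ multiplies them by $\Delta\phi$. Indeed, for real $\phi$ this map generates Bogoliubov automorphisms that preserve $\omega_n$, so it commutes with Wick ordering. In particular, $\operatorname{ad}_{H_0}$ multiplies the symbols by $-\Delta E$.

**Families of vectors.** For vectors $(\xi_x)_{x\in\Lambda}$ we set

$$\|\xi\|_\Lambda^2=L^{-d}\sum_x\|\xi_x\|^2=\sum_{q\in\Lambda^*}\Big\|L^{-d}\sum_xe^{iqx}\xi_x\Big\|^2.$$

In this norm, a convolution is bounded by the supremum of its Fourier multiplier. We write $b\Psi$ for the family $(b_x\Psi)_x$, and similarly for other operators that carry a site index.

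## 5. Stationary States of the Free Gas

Let $\tau_{x,t}$ denote the space-time translations of the free gas on $\mathbb Z^d$. Thus

$$\tau_{x,t}(a_y)=\sum_wG_t(x+y-w)\,a_w,\qquad G_t(x)=\int e^{ikx-itE(k)}dk.$$

We have $G_t\in\ell^1$, $\|G_t\|_2=1$ and $\overline{G_t}=G_{-t}$.

**Lemma 5.1.** *If $(q,\nu)\ne(0,0)$, the set $\{k:\pm E(k+q)\pm E(k)=\nu\}$ is null for each choice of the two signs. The level sets of $E$, and those of $e\cdot\nabla E$ for a unit vector $e$, are null.*

*Proof.* A nonconstant trigonometric polynomial has null level sets. The Fourier coefficients of $E(k+q)\pm E(k)$ are $h_z(e^{iqz}\pm1)$. With the plus sign they cannot all vanish, because the graph has an odd cycle. With the minus sign they all vanish only for $q=0$, because the graph is connected, and then the function is zero. Finally, $e\cdot\nabla E$ has the coefficients $i(e\cdot z)h_z$, and the support of $h$ spans $\mathbb R^d$. ∎

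A *field* is an operator $\tau_{x,t}(a_0)$ or its adjoint. For a product of fields $P=c_1\cdots c_m$, let $P_j$ be the same product with $c_j$ omitted.

**Lemma 5.2.** *Let $P=c_1\cdots c_m$ and $R=d_1\cdots d_{m'}$ be products of an odd number of fields, and let $\eta=\max_{j,l}|\{c_j,d_l\}|$. Then*

$$\Big\|\{P,R\}-\sum_{j,l}(-1)^{j+l}\{c_j,d_l\}\,P_jR_l\Big\|\le C_{m,m'}\,\eta^2.$$

*Proof.* The graded Leibniz rule gives

$$\{P,R\}=\sum_{j,l}(-1)^{j+l}\{c_j,d_l\}\;c_1\cdots c_{j-1}\,R_l\,c_{j+1}\cdots c_m.$$

Since $R_l$ is even, $\|[R_l,c_i]\|\le m'\eta$. Moving $R_l$ to the right proves the claim. ∎

*Proof of Theorem 3.4.* The invariant states form a compact convex set. The map $n\mapsto\omega_n$ is weak-$*$ continuous, so the mixtures of the $\omega_n$ also form a compact convex set. By the Krein–Milman theorem, it suffices to show that an extreme invariant state $\omega$ is some $\omega_n$.

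**Step 1: odd observables and two-point functions.** If $P$ is local and odd, its average $P^\ell$ over a cube of side $\ell$ satisfies $\|P^\ell\|^2\le\|\{(P^\ell)^*,P^\ell\}\|=O(\ell^{-d})$. Hence $\omega(P)=0$.

Translation invariance and boundedness give $\omega(a_0^*a_z)=\hat n(z)$ with $0\le n\le1$, and $\omega(a_0a_z)=\int e^{ikz}\varpi(k)\,dk$ with $\varpi$ bounded. Stationarity gives $e^{-2itE}\varpi=\varpi$ for all $t$. Thus $\varpi=0$ by Lemma 5.1.

**Step 2: ergodicity.** We work in the GNS representation, with cyclic vector $\xi$. Let $B$ be local and even. Its spatial averages converge on $\xi$ by the mean ergodic theorem, and they commute asymptotically with every local observable. They therefore converge strongly to a central element.

The time averages of this element converge strongly to a central element that is invariant under all $\tau_{x,t}$. By extremality, this element is a scalar [4, Theorem 4.3.17]. So $(B-\omega(B))\xi$ is orthogonal to all invariant vectors.

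By the spectral theorem, even local $B,B'$ with mean zero therefore satisfy

$$\omega\big(B^*\tau_{x,t}B'\big)=\int e^{i(qx-\nu t)}\,d\varrho(q,\nu),\tag{5.1}$$

with a finite complex measure $\varrho$ that has no atom at $(0,0)$.

**Step 3: Wick's rule.** Let $P=c_1\cdots c_m$ with $m$ odd and each $c_j$ of the form $a_y$ or $a_y^*$. Set

$$P'=P-\sum_j(-1)^{j-1}\omega(P_j)\,c_j,\qquad\tilde P_j=P_j-\omega(P_j).$$

We claim that $\omega(cP')=0$ for $c=a_0$ and for $c=a_0^*$. This is Wick's recursion formula. Together with Step 1, it implies $\omega=\omega_n$.

Let $\gamma_t=G_t$ if $c=a_0$, and $\gamma_t=G_{-t}$ if $c=a_0^*$. Then $\tau_{0,t}c=\sum_x\gamma_t(x)\tau_{-x,0}c$. Invariance of $\omega$ gives, for every $S>0$,

$$\omega(cP')=\omega(cZ),\qquad Z=\frac1S\int_0^S\sum_x\gamma_t(x)\,\tau_{x,t}P'\,dt.$$

Write $\mathbb M_SF=S^{-2}\int_0^S\int_0^SF(t-t')\,dt\,dt'$. By Cauchy–Schwarz and the group law for $G_t$,

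$$|\omega(cP')|^2\le\omega(Z^*Z)\le\omega(\{Z^*,Z\})=\mathbb M_SF,\qquad F(t)=\sum_x\gamma_t(x)\,\omega\big(\{P'^*,\tau_{x,t}P'\}\big).$$

Applying Lemma 5.2 to each pair of monomials gives

$$\{P'^*,\tau_{x,t}P'\}=\sum_{j,l}(-1)^{j+l}\{c_j^*,\tau_{x,t}c_l\}\,\tilde P_j^*\,\tau_{x,t}\tilde P_l+O(\eta_{x,t}^2).$$

Each anticommutator on the right is either zero or of the form $G_{\pm t}(x+z)$ with a fixed $z$. Their maximal modulus $\eta_{x,t}$ thus satisfies $\sum_x\eta_{x,t}^2\le C$.

We now use that $\mathbb M_Se^{i\nu t}$ lies in $[0,1]$ and tends to $1_{\{\nu=0\}}$ as $S\to\infty$.

The error term contributes at most $C\|G_t\|_\infty$ to $F(t)$, and

$$\|G_t\|_\infty^4\le\sum_x|G_t(x)|^4=\int e^{it\,[E(k+q)-E(k)-E(k'+q)+E(k')]}\,dq\,dk\,dk'.$$

The bracket vanishes only on a null set, by Lemma 5.1. Hence $\mathbb M_S\|G_t\|_\infty\to0$.

By (5.1), each main term contributes to $F(t)$ an expression of the form

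$$\pm\int d\varrho(q,\nu)\int e^{ikz}\,e^{-it\,[\nu\pm E(k+q)\pm E(k)]}\,dk.$$

Since $\varrho$ has no atom at $(0,0)$, Lemma 5.1 shows that this bracket vanishes only on a null set for $d|\varrho|\,dk$. So $\mathbb M_SF\to0$, which proves the claim. ∎

## 6. The Phonon Field and the Limit of the Occupation Numbers

Vectors with finitely many phonons are analytic for $H$, so $H$ is essentially self-adjoint on them. For fixed $L$, the $j$-th term of the Dyson series in $H_I$ has norm at most $(C_Lt)^j/\sqrt{j!}$ on such a vector, up to a constant. Hence $\Psi^t$ is differentiable in the graph norm of every power of the phonon number. This justifies the differentiations below.

**Lemma 6.1.**

(a) *For all $t\ge0$, $\|b\Psi^t\|_\Lambda\le C\lambda$ and $\|(b+b^*)\Psi^t\|_\Lambda\le C$.*

(b) *For all $t\ge0$ and every operator $Z$ on the fermions,*

$$|\langle\Psi^t,[H_I,Z]\Psi^t\rangle|\le CL^{d-1}\big(\|[V,Z]\Psi^t\|_\Lambda+\|[V,Z^*]\Psi^t\|_\Lambda\big).$$

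(c) *For each $\varepsilon>0$ there are a time $t_0$ and a neutral local observable $M$ with symbols $m_pV_p^n$, where $m_p$ does not depend on $n$, such that*

$$|2\operatorname{Re}m_p-2\pi J(\Delta k,\Delta E)|\le\varepsilon,\qquad\|(b+i\lambda M)\Psi^t\|_\Lambda\le\varepsilon\lambda$$

*for all $p$ that occur, all $t\ge t_0$ and all large $L$.*

*Proof.* Differentiate $e^{-iuH}b(e^{iu\nu}\zeta_x)\Psi^{t-u}$ in $u$ and integrate over $[0,t]$. The vector vanishes at $u=t$. We obtain the standard input–output identity (compare [18])

$$b_x\Psi^t=-i\lambda\int_0^t\sum_yc_u(x-y)\,e^{-iuH}V_y\,e^{iuH}\Psi^t\,du,\qquad c_u(x)=L^{-d}\sum_qe^{iqx}\hat J(q,u).\tag{6.1}$$

Convolution with $c_u$ has norm at most $\sup_q|\hat J(q,u)|$, which is integrable in $u$. This gives the first bound in (a). The second follows from $\|b_x^*\Psi\|^2=\|b_x\Psi\|^2+c_0(0)$.

For (b), write $[H_I,Z]=\lambda\sum_x[V_x,Z](b_x+b_x^*)$ and move $b_x^*$ to the other side of the scalar product. Then use Cauchy–Schwarz, (a) and $\lambda^2=L^{-1}$.

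For (c), we make three replacements in (6.1).

First, we restrict the integral to $u\le t_0$. Second, we replace $\hat J(\cdot,u)$ by its Fejér mean $\hat J_r(\cdot,u)$, so that $c_u$ becomes finitely supported. For $t_0$ and then $r$ large, each step costs at most $\varepsilon\lambda/3$ in the norm $\|\cdot\|_\Lambda$.

Third, we replace $e^{-iuH}V_ye^{iuH}$ by the local observable

$$V_y(u)=\sum_{j\le K}\frac{(-iu)^j}{j!}\operatorname{ad}_{H_0}^jV_y.$$

By (4.4), for $0\le v\le u\le t_0$,

$$\frac d{dv}\,e^{-ivH}V_y(u-v)\Psi^{t-v}=-ie^{-ivH}\big[H_U+H_I,V_y(u-v)\big]\Psi^{t-v}+O\big(C^{K+1}t_0^K/K!\big).$$

By locality, neutrality and (a), the commutator term has $\|\cdot\|_\Lambda$-norm at most $C_{K,t_0}\lambda$. So the third step costs at most $\varepsilon\lambda/3$ for $K$ and then $L$ large.

What remains is $-i\lambda M_x\Psi^t$, with a local $M$ that does not depend on $L$. By Section 4, its symbols are $m_pV_p^n$ with

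$$m_p=\int_0^{t_0}\hat J_r(\Delta k,u)\sum_{j\le K}\frac{(iu\Delta E)^j}{j!}\,du.$$

This is uniformly close to $\int_0^\infty\hat J(\Delta k,u)e^{iu\Delta E}du$. By Fourier inversion, the real part of that integral is $\pi J(\Delta k,\Delta E)$. ∎

We give $\mathcal K$ the weak topology, in which it is compact.

**Lemma 6.2.** *Every sequence $L\to\infty$ has a subsequence for which there are probability measures $\mu_T$ on $\mathcal K$, $T\ge0$, with*

$$\langle W(\varphi_1)\cdots W(\varphi_p)\rangle_T\to\int(g,\varphi_1)\cdots(g,\varphi_p)\,d\mu_T(g)$$

*for all $p$ and all $\varphi_j\in\mathcal T$, locally uniformly in $T$.*

*Proof.* By (4.3) and Lemma 6.1(b), the left side is Lipschitz in $T$, uniformly in $L$. Also $\|W(\varphi)\|\le\sum_z\|\varphi_z\|_\infty$. The Arzelà–Ascoli theorem and a diagonal argument give a subsequence along which all these expectations converge.

Consider bounded sequences of operators, indexed by $L$, modulo those that tend to zero in norm. The $W(\varphi)$ generate a commutative unital $C^*$-subalgebra of this quotient. For each $T$ the limits define a state on it, and hence a probability measure on its characters.

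A character defines a linear functional $l$ on $\mathcal T$. We have $W(|\varphi|^2)=L^{-d}d\Gamma(A^*A)+o(1)$ with $A=\operatorname{Op}\varphi$. So (4.1) gives

$$0\le l(|\varphi|^2)\le\int|\varphi|^2.$$

Cauchy–Schwarz yields $|l(\varphi)|\le\|\varphi\|_{L^2}$. Thus $l=(g,\cdot)$ for some $g\in L^2$, and the same inequality forces $0\le g\le1$. ∎

## 7. Replacing Local Observables by Occupation Numbers

In this section $T>0$ is fixed, and constants may depend on it. The letter $Y$ denotes a polynomial in finitely many $W(\varphi)$, and $Y(g)$ is the same polynomial in the numbers $(g,\varphi)$.

### 7.1 Microscopic Scales

**Lemma 7.1.** *For every neutral local observable $R$,*

$$\limsup_{L\to\infty}\Big|\int_0^T\langle Y\,R[\chi]\rangle_s\,ds\Big|\le C_{Y,\chi}\,T\,\sup_n|\omega_n(R)|.$$

*The constant does not depend on $R$, and it equals $1$ if $Y=1$ and $\chi=1$.*

*Proof.* We have $Y=\frac14\sum_{j=0}^3i^j(Y+i^j)^*(Y+i^j)$ and $[Y,R[\chi]]=o(1)$. Also, $\chi$ is a linear combination of nonnegative smooth functions. So it suffices to consider

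$$\omega^L(O)=\int_0^T\langle Z^*O[\chi]Z\rangle_s\,ds,\qquad Z=Y+i^j,\quad\chi\ge0.$$

These are uniformly bounded positive functionals on local observables. They vanish on monomials that are not neutral, because the fermion number is fixed.

Every limit point $\omega$ is translation invariant, since $\chi$ is smooth. For neutral $O$, Section 4 and Lemma 6.1(b) give

$$\frac1L\frac d{ds}\langle Z^*O[\chi]Z\rangle_s=\big\langle Z^*\,(i[H_0,O])[\chi]\,Z\big\rangle_s+O(L^{-1}).$$

Integrating in $s$ shows that $\omega([H_0,O])=0$. This also holds trivially for monomials that are not neutral. By (4.4), $\omega$ is stationary. Theorem 3.4 now gives $|\omega(R)|\le\omega(1)\sup_n|\omega_n(R)|$. ∎

### 7.2 Intermediate Scales

Let

$$W_q^z=L^{-d}\sum_xe^{iqx}B_x^z,\qquad I_\delta=\{q\in\Lambda^*:(\delta L)^{-1}\le|q|\le\delta\}.$$

By Parseval's identity, $\sum_q\|W_q^z\Psi\|^2\le1$ for every unit vector $\Psi$.

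**Lemma 7.2.** *For each $z_0\in\mathbb Z^d$,*

$$\lim_{\delta\to0}\ \limsup_{L\to\infty}\int_0^T\sum_{q\in I_\delta}\|W^{z_0}_q\Psi^{Ls}\|^2\,ds=0.$$

*Proof.* **Step 1: approximate stationarity.** For $\theta:\Lambda^*\to\mathbb C$, set $\check\theta(x)=L^{-d}\sum_q\theta(q)e^{iqx}$ and

$$Z=\sum_q\theta(q)(W_q^z)^*W_q^{z'}=L^{-d}\sum_{x,y}\check\theta(y-x)\,(B_x^z)^*B_y^{z'}.$$

We claim that

$$\Big|\int_0^T\langle i[H_0,Z]\rangle_s\,ds\Big|\le C\,(1+|z|+|z'|)\,\frac{\|\theta\|_\infty}L,\tag{7.1}$$

with $C$ independent of $z$ and $z'$.

Since $|\langle Z\rangle_s|\le\|\theta\|_\infty$, the bound holds with $H$ in place of $H_0$. It also holds for $H_U$. Indeed, commuting with $H_U$ multiplies $B_x^z$ by a number of size $O(|z|/L)$, and convolution with $\check\theta$ has norm $\|\theta\|_\infty$.

For $H_I$, we write

$$L^d[V_w,Z]=\sum_x[V_w,(B_x^z)^*]\sum_y\check\theta(y-x)B_y^{z'}+\sum_y\Big(\sum_x\check\theta(y-x)(B_x^z)^*\Big)[V_w,B_y^{z'}].$$

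Each outer sum has boundedly many nonzero terms, located at fixed offsets from $w$. In the second sum, $[V_w,B^{z'}_y]$ commutes with all but boundedly many $(B^z_x)^*$. As $|\check\theta|\le\|\theta\|_\infty$, it can be moved to the left at a cost of $C\|\theta\|_\infty$.

The convolutions then act directly on $\Psi$, which gives $\|[V,Z]\Psi\|_\Lambda\le CL^{-d}\|\theta\|_\infty$. The same holds for $Z^*$. Lemma 6.1(b) completes the proof of (7.1).

**Step 2: free evolution of each mode.** For smooth $\phi=\sum_z\phi_ze^{ikz}$, let $W_q(\phi)=\sum_z\phi_zW_q^z$. Then

$$i[H_0,W_q(\phi)]=|q|\,W_q(iD_q\phi),\qquad D_q(k)=\frac{E(k+q)-E(k)}{|q|}.$$

Fix $S>0$. For $0\le u\le S$, put $\phi^{q,u}(k)=e^{ikz_0+iuD_q(k)}$ and

$$\beta(u)=\int_0^T\sum_{q\in I_\delta}\|W_q(\phi^{q,u})\Psi^{Ls}\|^2\,ds.$$

We have to estimate $\beta(0)$.

All $k$-derivatives of $D_q$ are bounded uniformly in $q$. Hence $|\phi_z^{q,u}|\le w_z$ for a rapidly decreasing sequence $(w_z)$ that depends on $S$, but not on $q$ or $u$.

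The derivative $\beta'(u)$ is a sum over $z,z'$ of the integrals in (7.1), with

$$\theta(q)=1_{I_\delta}(q)\,|q|^{-1}\,\overline{\phi_z^{q,u}}\,\phi_{z'}^{q,u},\qquad\|\theta\|_\infty\le\delta L\,w_zw_{z'}.$$

Therefore $|\beta'(u)|\le C_S\delta$, and

$$\beta(0)\le\frac1S\int_0^S\beta(u)\,du+C_S\delta.\tag{7.2}$$

**Step 3: averaging.** Let $A_q=S^{-1}\int_0^S|\phi^{q,u}\rangle\langle\phi^{q,u}|\,du$, a positive operator on $L^2(\mathbb B)$. We split the Fourier series of $\phi^{q,u}$ at $|z|=R$. The low part is a trace of $A_q$ against the Gram matrix of the vectors $W_q^z\Psi^{Ls}$. This gives

$$\frac1S\int_0^S\beta\,du\le2\sup_{0<|q|\le\delta}\|A_q\|\int_0^T\sum_{|q|\le\delta}\sum_{|z|\le R}\|W_q^z\Psi^{Ls}\|^2ds+2T\Big(\sum_{|z|>R}w_z\Big)^2.\tag{7.3}$$

We bound $\|A_q\|$ by the Hilbert–Schmidt norm and use $D_q=\frac q{|q|}\cdot\nabla E+O(|q|)$. Then $\limsup_{q\to0}\|A_q\|\le\kappa(S)$, where

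$$\kappa(S)^2=\sup_{|e|=1}\int\min\Big\{1,\ \frac4{S^2\,|e\cdot(\nabla E(k)-\nabla E(k'))|^2}\Big\}\,dk\,dk'.$$

The integral is continuous in $e$, and by Lemma 5.1 it decreases to zero as $S\to\infty$. Dini's theorem gives $\kappa(S)\to0$.

It remains to bound the time integral in (7.3) independently of $R$. Choose $\ell$ with $\ell^d\ge\#\{z:|z|\le R\}$. By (4.2) and $0\le n\le1$,

$$\sum_{|z|\le R}\omega_n\big((B^{z,\ell})^*B^{z,\ell}\big)\le\int n^2\,dk+1\le2.$$

For small $\delta$, the Fourier multiplier of the average over $[0,\ell)^d$ has modulus at least $\frac12$ on $|q|\le\delta$. By Parseval's identity and Lemma 7.1, the time integral in (7.3) then has upper limit at most $8T$.

Combining this with (7.2) and (7.3), we find

$$\limsup_{\delta\to0}\ \limsup_{L\to\infty}\beta(0)\le16T\kappa(S)+2T\Big(\sum_{|z|>R}w_z\Big)^2.$$

Let $R\to\infty$, and then $S\to\infty$. ∎

### 7.3 The Replacement

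**Lemma 7.3.** *Along a subsequence as in Lemma 6.2, every neutral local observable $O$ satisfies*

$$\int_0^T\langle Y\,O[\chi]\rangle_s\,ds\to\int_0^Tds\int d\mu_s(g)\,Y(g)\int\chi(X)\,\omega_{g(X,\cdot)}(O)\,dX.$$

*Proof.* By Wick's rule, $\omega_n(O)$ is a linear combination of products $\hat n(z_1)\cdots\hat n(z_p)$. By (4.2), such a product differs from $\omega_n(B^{z_1,\ell}\cdots B^{z_p,\ell})$ by at most $p\,\ell^{-d/2}$, uniformly in $n$. By Lemma 7.1, we may therefore replace $O$ by the same linear combination of the products $B^{z_1,\ell}\cdots B^{z_p,\ell}$. In the limit, this costs $O(\ell^{-d/2})$.

Let $K_r$ be the Fejér kernel of order $r$ on $\mathbb T$, and set

$$\bar B_x^{z,r}=L^{-d}\sum_yK_r\Big(\frac{y-x}L\Big)B_y^z.$$

The families $B^{z,\ell}\Psi$ and $\bar B^{z,r}\Psi$ arise from $B^z\Psi$ through Fourier multipliers of modulus at most one. For large $L$, the difference of the multipliers is at most $C/(\ell\delta)$ on $|q|>\delta$, and at most $C/(r\delta)$ on $|q|<(\delta L)^{-1}$. Lemma 7.2 controls the remaining $q$. Hence

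$$\lim_{\ell,r\to\infty}\ \limsup_{L\to\infty}\int_0^T\big\|(B^{z,\ell}-\bar B^{z,r})\Psi^{Ls}\big\|^2_\Lambda\,ds=0.\tag{7.4}$$

By (7.4) and Cauchy–Schwarz, we can replace the rightmost factor $B_x^{z_p,\ell}$ by $\bar B_x^{z_p,r}$. We then move the new factor to the left, at a cost of $O(L^{-d})$, and repeat. All factors have norm at most one.

Expanding the Fejér kernels shows that $L^{-d}\sum_x\chi(x/L)\prod_j\bar B_x^{z_j,r}$ is a fixed polynomial in the $W(\varphi)$, up to $o(1)$. By Lemma 6.2, it contributes in the limit the factor

$$\int\chi\prod_j(K_r*g_{z_j})\,dX,\qquad g_z(X)=\int e^{ikz}g(X,k)\,dk.$$

Finally let $\ell,r\to\infty$. Since $K_r*g_z\to g_z$ in $L^2$, dominated convergence proves the lemma. ∎

## 8. The Time Derivative and Proof of the Main Results

**Lemma 8.1.** *Let $\mu_T$ be as in Lemma 6.2. Let $Y=W(\varphi_1)\cdots W(\varphi_p)$, and let $Y_j$ be this product without its $j$-th factor. Then*

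$$\int Y\,d\mu_T-\int Y\,d\mu_0=\sum_j\int_0^Tds\int d\mu_s(g)\,Y_j(g)\Big[(g,\mathcal D\varphi_j)+(Q(g),\varphi_j)\Big].\tag{8.1}$$

*Proof.* Fix $\varepsilon>0$, and take $M$ and $t_0$ from Lemma 6.1(c). Write $\Psi=\Psi^{Ls}$ and $\xi_x=(b_x+i\lambda M_x)\Psi$. Using $\lambda^2L=1$, we find

$$\begin{aligned}\frac d{ds}\langle Y\rangle_s={}&L\,\big\langle i[H_0+H_U,Y]\big\rangle_s\\&+\sum_x\big\langle[V_x,Y]M_x-M_x^*[V_x,Y]\big\rangle_s\\&+\lambda L\sum_x\Big(\big\langle\Psi,i[V_x,Y]\xi_x\big\rangle+\big\langle\xi_x,i[V_x,Y]\Psi\big\rangle\Big).\end{aligned}$$

We integrate over $[0,T]$ and treat the three lines separately.

**The transport term.** By (4.3) and Lemma 6.2, the first line gives the terms with $\mathcal D\varphi_j$ in (8.1).

**The collision term.** Let $A^z=\sum_y[V,B_y^z]$. Then

$$L^d[V_x,W(\varphi)]=\sum_z\varphi_z(x/L)A_x^z+O(L^{-1}).$$

The factors of $Y_j$ commute with local observables up to $O(L^{-d})$. So the second line equals

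$$\sum_{j,z}\big\langle Y_j\,(A^zM-M^*A^z)[\varphi_{j,z}]\big\rangle_s+O(L^{-1}),$$

and Lemma 7.3 applies to it.

For $\phi=\sum\phi_ze^{ikz}$, the observable $A=\sum\phi_zA^z$ has the symbols $\Delta\phi\,V_p^n$. Its adjoint has the symbols $-\overline{\Delta\phi}\,V_p^n$. Thus (4.5) gives

$$\omega_n(AM-M^*A)=-\sum_{p\ge1}\frac1{p!^2}\int2\operatorname{Re}m_p\;|V_p^n|^2\,\Pi_p^n\,\Delta\phi\;d\mathbf k\,d\mathbf k'.$$

By (2.1), this differs from $\int\phi\,Q(n)\,dk$ by at most $C\varepsilon\|\phi\|_\infty$.

**The memory term.** We have $\|[V_x,Y]\|\le CL^{-d}$, so the third line is at most $C\lambda L\|\xi\|_\Lambda$. This is at most $C\varepsilon$ for $s\ge t_0/L$. For $s<t_0/L$ it is bounded uniformly in $L$, by Lemma 6.1(a).

Letting $L\to\infty$ and then $\varepsilon\to0$ proves (8.1). ∎

*Proof of Theorem 3.2.* Fix a subsequence as in Lemma 6.2, and define

$$\bar\alpha(T)=\int\|g-f_T\|_{L^2}^2\,d\mu_T(g)\le1.$$

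By the product rule and density in $C^1$, equation (8.1) extends to time-dependent test functions $\varphi_j\in C^1([0,T]\times\mathbb T\times\mathbb B)$, with $\partial_s+\mathcal D$ in place of $\mathcal D$.

We apply it to $e_j^s=e_j\circ\Phi_{-s}$, which satisfies $(\partial_s+\mathcal D)e_j^s=0$. By (2.3), $\frac d{ds}(f_s,e_j^s)=(Q(f_s),e_j^s)$. The cases $p=1,2$ of (8.1) therefore give

$$\Big[\int(g-f_s,e_j^s)^2\,d\mu_s\Big]_{s=0}^{s=T}=2\int_0^Tds\int d\mu_s\;(g-f_s,e_j^s)\,\big(Q(g)-Q(f_s),e_j^s\big).$$

The flow $\Phi_s$ preserves Lebesgue measure, so $(e_j^s)_j$ is an orthonormal basis. By (2.2), $Q$ is Lipschitz on $\mathcal K$ in the $L^2$ norm. Summing over $j$, we obtain

$$\bar\alpha(T)\le\bar\alpha(0)+C\int_0^T\bar\alpha(s)\,ds.$$

Gronwall's lemma yields $\bar\alpha(T)\le e^{CT}\bar\alpha(0)$. Moreover, $\bar\alpha(0)\le\alpha(0)$ by Lemma 6.2 and monotone convergence.

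Now fix $T$ and $r$, and choose the subsequence so that it realizes the upper limit in Definition 3.1. By Bessel's inequality, that upper limit is at most $\bar\alpha(T)$. This proves (3.1).

If $\alpha(0)=0$, then $\mu_s=\delta_{f_s}$ for all $s$ and for every subsequence as in Lemma 6.2. So (3.2) follows from Lemma 6.2, and (3.3) follows from Lemma 7.3 with $Y=1$. ∎

*Proof of Proposition 3.3.* Pack $\Lambda$ with disjoint cubes of side $\ell=\lfloor\sqrt L\rfloor$, leaving a fraction $O(\ell/L)$ uncovered. In each cube take the $\ell^d$ periodic plane waves. These orbitals are orthonormal, and they correspond to disjoint phase space cells of measure $L^{-d}$. The expectation of $\operatorname{Op}\varphi$ in an orbital equals the value of $\varphi$ on its cell, up to $O(\ell^{-1})$.

Occupy the orbitals independently, each with probability equal to the mean of $f_0$ over its cell. Let $\psi$ be the resulting random Slater determinant. Then $\langle\psi,W(\varphi)\psi\rangle$ has mean $(f_0,\varphi)+o(1)$ and variance $O(L^{-d})$. By (4.2), the quantum variance of $W(\varphi)$ in $\psi$ is also $O(L^{-d})$.

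Hence the mean of

$$\sum_j2^{-j}\min\Big\{1,\ \big\|\big(W(e_j)-(f_0,e_j)\big)\psi\big\|^2\Big\}$$

tends to zero. For each $L$, let $\psi_L$ be a realization for which this sum does not exceed its mean. Then $\alpha(0)=0$. ∎
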